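\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fz}{\mathfrak{z}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

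\begin{document}
\title{Bounded multiplicities for $p$-adic symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a finite extension of $\Qp$, and
let $H$ be the group of fixed points of an involution of $G$. We show that
$\dim\Hom_H(\pi,\C)$ is bounded as $\pi$ runs over all irreducible smooth
representations of $G$. There is no restriction on $p$. For a pair defined over
a number field, one bound serves for all $p$ and all $p$-adic fields of bounded
degree. This proves a conjecture of Aizenbud and Avni for symmetric spaces over
such fields.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\Qp$, let $\bG$ be a connected reductive
group over $F$, and let $\theta$ be an $F$-involution of $\bG$. Put $G=\bG(F)$
and let $H$ be an open subgroup of finite index in $G^\theta$. For an
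irreducible smooth complex representation $\pi$ of $G$ and a character $\chi$
of $H$, the number
$$\dim\Hom_H(\pi,\chi)$$
is the multiplicity with which $\pi$ embeds in the representation smoothly
induced from $\chi$. It can be larger than one. The question of this article is
whether it stays bounded when $\pi$ varies.

Over the real numbers it does, for all spherical spaces, by a theorem of
Kobayashi and Oshima \cite{KO}. Aizenbud and Avni \cite{AA1} proved an analogue
over finite fields for groups of type $A$. They conjectured that for any
spherical space a single bound holds over all finite fields and all local
fields of characteristic zero.

For $p$-adic symmetric spaces, Delorme \cite{De} showed that each multiplicity
is finite; see also \cite{AAG} and \cite[Theorem 5.1.5]{SV}. These arguments
bound the multiplicity by the dimension of a space of fixed vectors in $\pi$,
and that dimension grows with the depth of $\pi$. For odd $p$, Hakim and
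Murnaghan \cite{HM} gave a formula for the multiplicities of the supercuspidal
representations constructed by Yu \cite{Yu}. Also for odd $p$, Aizenbud and
Avni \cite{AA2} bounded the multiplicities for symmetric pairs of compact
$p$-adic groups. To our knowledge no bound valid for all $\pi$ was available
for a general symmetric pair, even over a single field. We prove the following.

\begin{theorem}\label{thm:A}
Let $H_0$ be an open subgroup of $H$. There is a constant $C$ such that
$$\dim\Hom_H(\pi,\chi)\le C$$
for all irreducible smooth representations $\pi$ of $G$ and all characters
$\chi$ of $H$ which are trivial on $H_0$.
\end{theorem}

The proof works for every $p$, including $p=2$, and for wildly ramified groups.
It uses no construction of supercuspidal representations. For large $p$ the
results of \cite{Fi}, \cite{HM} and \cite{AA2} can be combined to give a bound
independent of $p$. We do this in Section~\ref{sec:large}. Theorem~\ref{thm:A}
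covers the remaining primes, and we obtain our second result.

\begin{theorem}\label{thm:B}
Let $\bG$ and $\theta$ be defined over a number field $k$, let
$\bX=\bG/\bG^\theta$, and let $D\ge1$. There is a constant $C$ such that
$$\dim\Hom_{\bG(F)}\bigl(\pi,C^\infty(\bX(F))\bigr)\le C$$
for all primes $p$, all $p$-adic fields $F\supset k$ with $[F:\Qp]\le D$, and
all irreducible smooth representations $\pi$ of $\bG(F)$.
\end{theorem}

Some restriction on $F$ is necessary. If $\bX=\GL_n/\mathrm{O}_n$ and $p=2$,
the trivial representation occurs at least
$|F^\times/F^{\times2}|=2^{[F:\mathbb{Q}_2]+2}$ times. We do not decide whether
the bound on the degree is needed for odd $p$, and we do not treat spherical
spaces which are not symmetric.

We take one tool from the method by which Nadimpalli \cite[\S3.1, \S4]{Na}
finds the typical representations inside a parabolically induced representation
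of $\GL_n(F)$. He moves through a chain of compact open subgroups one abelian
layer at a time. At each step Clifford theory produces a matrix, and the
stabiliser of this matrix shows whether the corresponding constituents may be
discarded. In his situation the matrices are nilpotent, and only the first
layer survives. We apply the Clifford step to an arbitrary representation of $G$.
The nilpotent part of the matrix can again be discarded. The semisimple part
either lets us pass one more layer, or replaces $G$ by a smaller reductive
stabiliser. We end with a character of a compact open subgroup which occurs in
$\pi$ with bounded multiplicity. We then show that a bounded number of double
cosets in $H\backslash G$ detect all the $H$-equivariant linear forms through
this character.

Several other ideas are borrowed. The removal of nilpotent parts goes back to
Howe \cite{Ho} and to Moy and Prasad \cite{MP}. Our compact subgroups are
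coarse versions of those of Adler \cite{Ad} and Yu \cite{Yu}. The bound for the
multiplicity of the character follows Bernstein's proof of uniform
admissibility \cite{Be}. That a distinguished datum has a $\theta$-stable
twisted Levi subgroup was found, in the tame case, in \cite{HM}. The last step
is the wavefront argument of \cite{AAG,De,SV}, applied inside that subgroup.

\section{Preliminaries}

\subsection{Basic notation}
Restriction of scalars does not change $G$ or $H$. {\bf Until the end of
Section~\ref{sec:proof} we therefore assume that $F=\Qp$.} Algebraic groups are
written in bold, their groups of rational points in italics, and their Lie
algebras over $\Qp$ in gothic letters.

We form $\bG\rtimes\langle\vartheta\rangle$, where $\vartheta$ has order two
and acts by $\theta$, and we embed this group in some $\GL_N$. For $g\in G$ let
$\theta_g$ be conjugation by $g^{-1}\vartheta g$. Its group of fixed points in
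$G$ is $g^{-1}G^\theta g$. We give $\fg\subset M_N(\Qp)$ the maximum norm. The
form $\langle X,Y\rangle=\operatorname{tr}(XY)$ on $\fg$ is non-degenerate and
is invariant under $G$ and $\theta$. For a $\Zp$-submodule $\fj$ of $\fg$ we
put $\fj^\perp=\{\Gamma:\langle\Gamma,\fj\rangle\subset\Zp\}$. We fix a
character $\Psi$ of $\Qp$ with kernel $\Zp$.

A {\bf twisted Levi subgroup} $\bL$ is the centraliser of a $\Qp$-torus of
$\bG$. It is connected and reductive, and has finite index in its normaliser in
$\bG\rtimes\langle\vartheta\rangle$. The centraliser in $\bL$ of a semisimple
element of $\fl$ is again a twisted Levi subgroup.

We shall use the following consequence of the Jacobson--Morozov theorem. If
$X=X_s+X_n$ is a Jordan decomposition in the Lie algebra of a reductive group,
then some rational cocharacter $\lambda$ satisfies
$\Ad(\lambda(t))X=X_s+t^2X_n$. In particular $X_s$ lies in the closure of the
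orbit of $X$ under any subgroup of finite index of the group of rational
points.

\subsection{Lattices and characters}
We call a lattice $\fj$ in $\fg$ {\bf powerful} if $\fj\subset p^2M_N(\Zp)$ and
$[\fj,\fj]\subset p^2\fj$. Here $[\fj,\fj]$ is the $\Zp$-span of the brackets.

\begin{lemma}\label{lem:exp}
Let $\fj$ be powerful. Then $J=\exp\fj$ is a compact open subgroup of $G$, and
$\exp$ carries Haar measure to Haar measure. Moreover:
\begin{enumerate}
\item If $\fj=\fj_1\oplus\dots\oplus\fj_k$ as a $\Zp$-module, then
$(X_i)\mapsto\exp X_1\cdots\exp X_k$ is a measure-preserving bijection from
$\prod\fj_i$ onto $J$.
\item If $\Gamma\in\fg$ and $\langle\Gamma,[\fj,\fj]\rangle\subset p^2\Zp$,
then $\psi_\Gamma(\exp X)=\Psi(\langle\Gamma,X\rangle)$ is a character of $J$.
It determines, and is determined by, the coset $\Gamma+\fj^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
The estimates for the Campbell--Hausdorff series \cite[Chapters 6 and 9]{DDMS}
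show that $\log(\exp X\exp Y)-X-Y$ lies in $p^{-1}[\fj,\fj]$ for $X,Y\in\fj$.
They also show that it has Lipschitz constant at most $1/p$ for the norm with
unit ball $\fj$. The first fact shows that $J$ is a group and gives (2). By the
second, the translations of $J$ and the map in (1) are bijective isometries of
$\fj$ in logarithmic coordinates.
\end{proof}

We say that $\pi$ {\bf contains} $(J,\psi_\Gamma)$ if $J$ acts by $\psi_\Gamma$
on a non-zero vector of $\pi$. The next lemma is the step of Clifford theory
across one abelian layer.

\begin{lemma}\label{lem:clifford}
Let $\fj'\subset\fj$ be powerful lattices with $[\fj,\fj]\subset p^2\fj'$, and
let $\langle\Gamma,[\fj,\fj]\rangle\subset p^2\Zp$. If $\pi$ contains
$(J',\psi_\Gamma)$, then $\pi$ contains $(J,\psi_{\Gamma'})$ for some
$\Gamma'\in\Gamma+\fj'^\perp$.
\end{lemma}

\begin{proof}
Each such $\Gamma'$ defines a character of $J$ which extends
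$\psi_\Gamma|_{J'}$. This gives $[\fj:\fj']=[J:J']$ distinct characters. Their
sum is therefore $\ind_{J'}^J\psi_\Gamma$, and Frobenius reciprocity applies.
\end{proof}

\subsection{Symmetric subgroups}

\begin{lemma}\label{lem:small}
There is an $\varepsilon>0$ with the following property. If all eigenvalues of
$X\in\fh$ have absolute value at most $\varepsilon$, then $\exp X$ is
$H$-conjugate to an element of $H_0$.
\end{lemma}

\begin{proof}
Let $U$ be an open neighbourhood of $0$ in $\fh$ with $\exp U\subset H_0$. The
identity component of $\bG^\theta$ is reductive, so $\fh$ has finitely many
$H$-classes of Cartan subalgebras. On each Cartan subalgebra the largest
absolute value of an eigenvalue is a norm. So for small $\varepsilon$ the
element $X_s$ has an $H$-conjugate in $U$. As $X_s$ is in the closure of the
$H$-orbit of $X$, the same holds for $X$.
\end{proof}

\begin{lemma}\label{lem:polar}
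Let $\bL$ be a twisted Levi subgroup. There are a compact set $\Omega\subset L$
and finitely many pairs $(g_j,\bA_j)$ such that
$$\{g\in G:\theta_g(\bL)=\bL\}
=\bigcup_j\ \bigcup_{\lambda\in X_*(\bA_j)}H\,g_j\,\lambda(p)\,\Omega .$$
Here $g_j\in G$, the involution $\theta_j=\theta_{g_j}$ preserves $\bL$, and
$\bA_j$ is a split torus of $\bL$ on which $\theta_j$ acts by inversion.
\end{lemma}

\begin{proof}
The map $g\mapsto g^{-1}\vartheta g$ is injective on $G^\theta\backslash G$. It
sends the set on the left into the variety of involutions in the normaliser of
$\bL$. Every $\bL$-class is open in this variety, because the tangent space at
$x$ is $\ker(1+\Ad x)=(1-\Ad x)\fl$. So there are finitely many such classes.
The rational points of each form finitely many $L$-orbits \cite[\S6]{BS}. Hence
our set is a finite union of double cosets $G^\theta gL$.

The theorem of Benoist and Oh \cite[Theorem 1.1]{BO} holds over every local
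field of characteristic different from two. It says that $L$ is a finite union
of sets $L^{\theta_g}A\,\Omega$, where $\Omega$ is compact and $\bA$ is a split
torus inverted by $\theta_g$. We absorb the maximal compact subgroup of $A$
into $\Omega$. Finally $gL^{\theta_g}g^{-1}\subset G^\theta$, and $G^\theta$ is
a finite union of cosets of $H$.
\end{proof}

\section{Sequences of representations}

We shall prove Theorem~\ref{thm:A} by studying a sequence $\pi=(\pi_n)$ of
irreducible smooth representations. Fix a non-principal ultrafilter on the set
of indices $n$. {\bf We omit the index $n$. Limits are taken along the
ultrafilter, and an assertion about sequences means that it holds for all $n$
in a member of the ultrafilter.} The words ``constant'' and ``fixed'' mean
independent of $n$. Thus a bounded sequence in $\fg$ converges, and a sequence
of positive integers is either constant or tends to infinity. If an assertion
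depending on a positive integer $k$ holds for every constant $k$, then it holds
for some sequence $k\to\infty$.

Fix a twisted Levi subgroup $\bL$ and let $\fz$ be the centre of $\fl$. Let $I$
be the set of orbits of
$\operatorname{Gal}(\overline{\mathbb{Q}}_p/\Qp)\times\{\pm1\}$ on the non-zero
weights in $\fg\otimes\overline{\mathbb{Q}}_p$ of the connected centre of
$\bL$. We get an orthogonal $L$-stable decomposition
$$\fg=\fl\oplus W,\qquad W=\bigoplus_{i\in I}\fg_i .$$
For $Z\in\fz$ the number $|Z|_i=|\alpha(Z)|$ is the same for all $\alpha\in i$.
A sequence $Z$ in $\fz$ is {\bf generic} if $|Z|_i\to\infty$ for all $i$. For
generic $Z$ we put
$$d_i=\lfloor\tfrac12\log_p|Z|_i\rfloor,\qquad d=\min_i d_i,$$
with $d=\infty$ if $\bL=\bG$. Let $s$ be the endomorphism of $\fg$ which is the
identity on $\fl$ and is multiplication by $p^{d_i}$ on $\fg_i$. It is
self-adjoint and commutes with $\Ad L$.

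The operator $T=s\circ\ad Z\circ s$ on $W$ is diagonal in a fixed basis over
$\overline{\mathbb{Q}}_p$, and its eigenvalues have absolute value in
$[1,p^2)$. So {\bf $T$ and $T^{-1}$ are bounded}. If $[\fg_i,\fg_j]$ has a
non-zero component in $\fg_k$, then $|Z|_k\le\max(|Z|_i,|Z|_j)$, and therefore
$d_i+d_j\ge d_k+d$.

Fix lattices $\Lambda_0\subset\fl$ and $\Lambda_W\subset W$. Their duals are
taken in $\fl$ and in $W$. By the preceding remarks there is a constant $c\ge0$
such that $\Lambda_0+s\Lambda_W\subset p^{-c}M_N(\Zp)$ and
\begin{equation}\label{eq:brackets}
\begin{aligned}
[\Lambda_0,\Lambda_0]&\subset p^{-c}\Lambda_0,&
[s\Lambda_W,s\Lambda_W]&\subset p^{2d-c}\Lambda_0\oplus p^{d-c}s\Lambda_W,\\
[\Lambda_0,s\Lambda_W]&\subset p^{-c}s\Lambda_W,\qquad&
\langle Z,[s\Lambda_W,s\Lambda_W]\rangle&\subset p^{-c}\Zp .
\end{aligned}
\end{equation}
Note also that $\langle Z,[\fl,\fg]\rangle=0$. Put $c_0=c+2$ and
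$$\fj(r,a)=p^r\Lambda_0\oplus p^as\Lambda_W,\qquad\text{so that}\qquad
\fj(r,a)^\perp=p^{-r}\Lambda_0^\perp\oplus p^{-a}s^{-1}\Lambda_W^\perp .$$
If $a\ge c_0$ and $c_0\le r\le2d$, then \eqref{eq:brackets} shows that
$\fj(r,a)$ is powerful and that $\psi_Z$ is a character of
$J(r,a)=\exp\fj(r,a)$. Let $V(r,a)$ be the subspace of $\pi$ on which $J(r,a)$
acts by $\psi_Z$. It increases with $r$ and $a$. Another choice of $\Lambda_0$
and $\Lambda_W$ gives lattices lying between $\fj(r+m,a+m)$ and $\fj(r-m,a-m)$,
for a constant $m$.

\begin{definition}
A {\bf datum} for $\pi$ is a triple $(\bL,Z,r)$ of the following kind. The
group $\bL$ is a fixed twisted Levi subgroup, $Z$ is a generic sequence in
$\fz$, and $r\ge c_0$ is a sequence of integers with $2d-r\to\infty$. We
require that $V(r,a)\ne0$ for some constant $a\ge c_0$.
\end{definition}

\begin{theorem}[Main]\label{thm:main}
Let $\pi$ be a sequence of irreducible smooth representations of $G$.
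\begin{enumerate}
\item There is a datum $(\bL,Z,r_0)$ for $\pi$ in which $r_0$ is constant.
\end{enumerate}
For such a datum the following hold.
\begin{enumerate}
\setcounter{enumi}{1}
\item For all constants $r,a\ge c_0$, the dimension of $V(r,a)$ is bounded.
\item There are constants $r',a'$ and fixed elements $g_1,\dots,g_m\in G$ with
the following property. For every character $\chi$ of $H$ trivial on $H_0$,
every non-zero element of $\Hom_H(\pi,\chi)$ is non-zero on one of the spaces
$\pi(g_j)V(r',a')$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Theorem~\ref{thm:A} holds.
\end{corollary}

\begin{proof}
Otherwise there are $\pi_n$ and $\chi_n$ with $\dim\Hom_H(\pi_n,\chi_n)\ge n$.
By (3) this dimension is at most $m\dim V(r',a')$, which is bounded by (2).
\end{proof}

\subsection{Conjugation into the twisted Levi subgroup}
In this subsection $\bL$ is fixed and $Z$ is generic.

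\begin{lemma}\label{lem:slice}
For every constant $a\ge c_0$ there are constants $b\ge0$ and $r(a)\ge c_0$
with the following property. Let $r\ge r(a)$ satisfy $2d-r\to\infty$, and let
$Y\in\fl$ satisfy $p^{2d}Y\to0$. Then every $\Gamma\in Z+Y+\fj(r,a)^\perp$ can
be written as
$$\Gamma=\Ad(g)(Z+Y+Y'),\qquad Y'\in p^{-r}\Lambda_0^\perp,\quad
g\in\exp(p^{-b}s\Lambda_W),$$
and $g$ normalises both $\fj(r,a)$ and $\fj(r,c_0)$.
\end{lemma}

\begin{proof}
If $W=0$ we take $g=1$, and the condition on $Y$ is empty. Otherwise write
$\Gamma=Z+Y_1+s^{-1}w$ with $Y_1\in Y+p^{-r}\Lambda_0^\perp$ and
$w\in p^{-a}\Lambda_W^\perp$. Then $p^{2d}Y_1\to0$. This limit, and all the
estimates below, are uniform in $\Gamma$.

For $u\in W$ put $D_u=s\circ\ad(su)\circ s^{-1}$. Its adjoint is
$-s^{-1}\circ\ad(su)\circ s$. By \eqref{eq:brackets} the adjoint maps $\fl$
into $W$ with norm $O(\|u\|)$, and has norm $O(p^{-d}\|u\|)$ on $W$. It follows
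that $\|D_u\|=O(\|u\|)$, that the $W$-component of $D_u$ has norm
$O(p^{-d}\|u\|)$, and that $\|D_uD_{u'}\|=O(p^{-d}\|u\|\,\|u'\|)$.

For $(y,u)$ in a fixed ball of $\fl\times W$ consider
\begin{align*}
\Phi(y,u)&=s\bigl(\Ad(\exp su)(Z+Y_1+y)-Z-Y_1\bigr)\\
&=y-\sum_{k\ge1}\frac1{k!}D_u^{k-1}\bigl(Tu+s^2[Y_1+y,u]\bigr).
\end{align*}
Put $\Phi_0(y,u)=y-Tu-\frac12(D_uTu)_{\fl}$, where the subscript denotes the
component in $\fl$. By the estimates above, $\Phi-\Phi_0$ and its Lipschitz
constant tend to zero on every fixed ball. The map $\Phi_0:\fl\times W\to\fg$
is bijective. Its inverse is a polynomial map of degree at most two with
bounded coefficients, since $T^{-1}$ is bounded. Hence
$$\xi\longmapsto w-(\Phi-\Phi_0)(\Phi_0^{-1}\xi)$$
is a contraction of the ball $\|\xi-w\|\le1$. Its fixed point gives a solution
of $\Phi(y,u)=w$, that is, of $\Gamma=\Ad(\exp su)(Z+Y_1+y)$. The norms of $y$
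and $u$ are bounded by a constant which depends on $a$ but not on $r$ or $Y$.

Choose $b$ so that $u\in p^{-b}\Lambda_W$. Choose $r(a)\ge a+b+c_0$ so that
$y\in p^{-r(a)}\Lambda_0^\perp$. For $c_0\le a'\le a$, \eqref{eq:brackets}
gives
$$[su,\fj(r,a')]\subset\fj\bigl(2d+a'-b-c,\ \min(r,d+a')-b-c\bigr)
\subset p^2\fj(r,a').$$
So $g=\exp su$ normalises $\fj(r,a')$.
\end{proof}

\begin{lemma}\label{lem:recover}
Suppose that $r\to\infty$ and $2d-r\to\infty$. Let $Y\in\fl$ be such that
$p^rY$ is bounded. If $\pi$ contains $(J(r,a),\psi_{Z+Y})$ for some constant
$a\ge c_0$, then $\pi$ contains $(J(r,c_0),\psi_{Z+Y})$.
\end{lemma}

\begin{proof}
By \eqref{eq:brackets}, Lemma~\ref{lem:clifford} applies to
$\fj(r,a)\subset\fj(r,c_0)$ and to $Z+Y$. So $\pi$ contains
$(J(r,c_0),\psi_\Gamma)$ for some $\Gamma\in Z+Y+\fj(r,a)^\perp$. By
Lemma~\ref{lem:slice} this pair is conjugate to $(J(r,c_0),\psi_{Z+Y+Y'})$ with
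$Y'\in\fj(r,c_0)^\perp$.
\end{proof}

\begin{lemma}\label{lem:E}
Let $a\ge c_0$ and $r\ge r(a)$ be constants. There is a subgroup $E$ of $G$
which normalises $(J(r,a),\psi_Z)$, contains $J(r,a)$ with bounded index, and
satisfies
$$Z+\fj(r,a)^\perp=\Ad(E)(Z+p^{-r}\Lambda_0^\perp).$$
\end{lemma}

\begin{proof}
Since $d\to\infty$, the lattice $\fj(r,-b)$ is powerful. The group
$\exp\fj(r,-b)$ contains $J(r,a)$ with index $p^{(a+b)\dim W}$. Let $E$ be the
normaliser of $(J(r,a),\psi_Z)$ in this group. Apply Lemma~\ref{lem:slice} with
$Y=0$. The element $g$ preserves $\fj(r,a)^\perp$, and it moves one point of
the coset $Z+\fj(r,a)^\perp$ to another. So it preserves this coset, and
$g\in E$.
\end{proof}

\begin{lemma}\label{lem:rigid}
For every constant $r$ there is a constant $C_r$ with the following property.
Let $Y_1,Y_2\in p^{-r}\Lambda_0^\perp$, $x\in G\rtimes\langle\vartheta\rangle$
and $\eta=\pm1$ satisfy $\Ad(x)(Z+Y_1)=\eta(Z+Y_2)$. Then $x$ normalises $\bL$
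and $\|\Ad(x)Z-\eta Z\|\le C_r$. If $x\in G$ and $\eta=1$, then $x\in L$.
\end{lemma}

\begin{proof}
The operator $\ad(Z+Y_i)$ preserves $\fl$ and $W$. Its eigenvalues on $\fl$ are
bounded. On $W$ it equals $s^{-1}(T+s^2\ad Y_i)s^{-1}$, whose inverse tends to
zero. So $\fl$ is the sum of the generalised eigenspaces for the eigenvalues
below a fixed bound. Hence $\Ad(x)\fl=\fl$, and $x$ normalises $\bL$. The
normaliser of $\bL$ acts on $\fz$ through a fixed finite group. Projecting the
given equation to $\fz$ along $[\fl,\fl]$, we obtain the bound $C_r$.

Let $x\in G$ and $\eta=1$. Let $Z'\in\fz$ be the average of the finitely many
elements $\Ad(x)^kZ$. Then $Z'-Z$ is bounded, so no weight occurring in $W$
vanishes on $Z'$. The centraliser of $Z'$ in $\bG$ is therefore $\bL$, and it
contains $x$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection*{The existence of a datum with constant $r$}
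Every smooth representation has a vector fixed by an open subgroup. So
$(\bG,0,r)$ is a datum for a suitable sequence $r$. Choose a datum $(\bL,Z,r)$
with $\dim\bL$ minimal. We suppose that $r\to\infty$ in every datum with this
group $\bL$, and derive a contradiction.

By Lemma~\ref{lem:recover}, $\pi$ contains $(J(r,c_0),\psi_Z)$. Let
$\Lambda_{\fz}$ be the projection of $\Lambda_0^\perp$ to $\fz$. As
$2d-r\to\infty$, adding an element of $p^{-r}\Lambda_{\fz}$ to $Z$ changes
neither the numbers $|Z|_i$ nor $s$. For each $n$ consider the pairs $(Z',r')$
with $Z'\in Z+p^{-r}\Lambda_{\fz}$ and $c_0\le r'\le r$ such that $\pi$
contains $(J(r',c_0),\psi_{Z'})$. Choose one with $r'$ least. This gives a new
datum, which we again call $(\bL,Z,r)$. We still have $r\to\infty$, and now
\begin{equation}\label{eq:least}
\pi\text{ does not contain }(J(r-1,c_0),\psi_{Z+p^{-r}z})
\text{ for any }z\in\Lambda_{\fz}.
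\end{equation}

Let $y\in\fl$ be fixed, and put $r_1=\lceil r/2\rceil+c_1$ with $c_1$ constant.
By \eqref{eq:brackets},
$$[\fj(r_1,c_0),\fj(r_1,c_0)]\subset\fj(r+2c_1-c,\,c_0+2).$$
If $c_1$ is large enough in terms of $y$, Lemma~\ref{lem:clifford} therefore
gives the following statement.
\begin{itemize}
\item[($*$)] If $0\le k\le r/4$ and $\pi$ contains
$(J(r-k,c_0),\psi_{Z+p^{-r}y})$, then $\pi$ contains
$(J(r_1,c_0),\psi_{Z+p^{-r}y'})$ for some $y'\in y+p^k\Lambda_0^\perp$.
\end{itemize}
The component in $W$ produced by that lemma has been dropped, since it lies in
$\fj(r_1,c_0)^\perp$.

Let $\mathcal{Y}$ be the set of fixed elements $y\in\fl$ such that $\pi$
contains $(J(r-k,c_0),\psi_{Z+p^{-r}y})$ for every constant $k\ge0$. For given
$k$ this character depends only on $y$ modulo $p^k\Lambda_0^\perp$. So
$\mathcal{Y}$ is closed. Applying ($*$) with $y=0$ and $k=0$, we get a sequence
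$y'$ in $\Lambda_0^\perp$. Its limit lies in $\mathcal{Y}\cap\Lambda_0^\perp$.

The set $\mathcal{Y}$ is stable under $L$. Indeed, let $g\in L$ and
$y\in\mathcal{Y}$. As $g$ commutes with $s$, there is a constant $m\ge0$ with
$$J(r-k,c_0+m)\subset g\,J(r-k-m,c_0)\,g^{-1}.$$
So $\pi$ contains $(J(r-k,c_0+m),\psi_{Z+p^{-r}\Ad(g)y})$.
Lemma~\ref{lem:recover} allows us to replace $c_0+m$ by $c_0$.

We can now discard the nilpotent part. Since $\mathcal{Y}$ is closed and
$L$-stable, it contains the semisimple part $y$ of an element of
$\Lambda_0^\perp$. If $y$ were central it would lie in $\Lambda_{\fz}$,
contrary to \eqref{eq:least}. So the centraliser $\bL'$ of $y$ in $\bL$ is a
smaller twisted Levi subgroup. We shall construct a datum with group $\bL'$. A
prime marks the objects attached to $\bL'$.

The condition defining $y\in\mathcal{Y}$ holds for some sequence $k\to\infty$,
and we may take $k\le r/4$. By ($*$), $\pi$ contains
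$(J(r_1,c_0),\psi_{Z+p^{-r}y'})$ with $y'\to y$. The map $L\times\fl'\to\fl$,
$(g,x)\mapsto\Ad(g)x$, is a submersion at $(1,y)$. So $y'=\Ad(g)y''$, where
$g\to1$ in $L$ and $y''\to y$ in $\fl'$. Such a $g$ fixes $Z$ and normalises
$\fj(r_1,c_0)$. We may thus assume that $y'\in\fl'$.

Put $Z'=Z+p^{-r}y\in\fz'$, and let $\alpha$ be a non-zero weight of the
connected centre of $\bL'$. If $\alpha$ occurs in $W$, then
$|\alpha(Z')|=|\alpha(Z)|$. If $\alpha$ occurs in $\fl$, then
$|\alpha(Z')|=p^r|\alpha(y)|$ with $\alpha(y)\ne0$. Hence $Z'$ is generic and
$2d'=r+O(1)$. Moreover $s'=s$ on $W$, while on $W'\cap\fl$ the map $s'$ acts by
scalars $p^{r/2+O(1)}$.

Let $r'=r-k'$, where $k'\to\infty$ so slowly that $k'\le r/4$ and
$p^{-k'}(y'-y)\to0$. Then $2d'-r'\to\infty$. For a large constant $a$ we have
$\fj'(r',a)\subset\fj(r_1,c_0)$. We also have
$p^{-r}(y'-y)\in\fj'(r',a)^\perp$, because $y'-y$ lies in $\fl'$. So $\pi$
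contains $(J'(r',a),\psi_{Z'})$, and $(\bL',Z',r')$ is a datum. This
contradicts the choice of $\bL$ and proves (1).

\subsection*{The dimension of $V(r,a)$}
Let $\bA$ be a maximal split torus of $\bL$. Let $K\subset L$ be the stabiliser
of a special point of the extended apartment of $\bA$. By the Cartan
decomposition \cite[3.3.3]{Ti} there is a finite subset $\Xi$ of the
centraliser of $\bA$ in $L$ such that
\begin{equation}\label{eq:cartan}
L=\bigcup_{z\in\Xi}\ \bigcup_{\lambda\in X_*(\bA)}K\,z\,\lambda(p)\,K .
\end{equation}
The group $K$ consists of the $\Zp$-points of a smooth affine model of $\bL$,
in which $\bA$ extends to a split torus \cite[3.4.1, 3.5]{Ti}. Every algebraic
representation of $\bL$ has a lattice stable under this model
\cite[\S2.2]{Se}. Statement (2) does not depend on the choice of $\Lambda_0$
and $\Lambda_W$. So we may assume that both are $K$-stable and are the direct
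sums of their intersections with the weight spaces of $\bA$. The same is then
true of $\fj(r,a)$. We may also enlarge $r$, so that $r\ge r(a)$ and
$\exp(p^r\Lambda_0)\subset K$.

Write $\fj,J,V$ for $\fj(r,a),J(r,a),V(r,a)$. Let
$$e=\int_J\psi_Z(h)^{-1}\pi(h)\,dh$$
be the projection onto $V$. We write $g$ for $\pi(g)$. Since $\pi$ is
irreducible and admissible, the operators $ege$ with $g\in G$ span $\End(V)$.

Suppose that $ege\ne0$. Then $\psi_Z$ and $\psi_{\Ad(g)Z}$ agree on
$\exp(\fj\cap\Ad(g)\fj)$. This means that
$Z-\Ad(g)Z\in\fj^\perp+\Ad(g)\fj^\perp$, so $Z+\fj^\perp$ meets
$\Ad(g)(Z+\fj^\perp)$. Lemmas~\ref{lem:E} and~\ref{lem:rigid} give $g\in ELE$.
The groups $E$ and $K$ commute with $e$, and each has a subgroup of bounded
index which acts on $V$ by scalars. By \eqref{eq:cartan}, $(\dim V)^2$ is
therefore at most a constant times the dimension of the span of the operators
$e\,z\lambda(p)\,e$.

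Let $t=\lambda(p)$. Write $\fj=\fj^+\oplus\fj^0\oplus\fj^-$ according to the
signs of the weights of $\lambda$. By Lemma~\ref{lem:exp} we have
$e=e^+e^0e^-$, where the factors are the corresponding integrals over
$\exp\fj^+$, $\exp\fj^0$ and $\exp\fj^-$. The element $t^{-1}$ fixes $Z$ and
maps $\fj^0\oplus\fj^-$ into itself, so $e^0e^-te=te$. If $g\in L$ and
$\Ad(g)\fj^+\subset\fj$, then in the same way $ege^+=eg$. Thus
\begin{equation}\label{eq:product}
(ege)(ete)=egte\qquad\text{if }g\in L\text{ and }\Ad(g)\fj^+\subset\fj .
\end{equation}

The group $X_*(\bA)$ is a finite union of finitely generated monoids $S$, on
each of which no weight of $\bA$ in $\fg$ changes sign. Let
$\lambda_1,\dots,\lambda_l$ generate $S$, and put $t_i=\lambda_i(p)$. By
\eqref{eq:product} the operators $et_ie$ commute. Let $\mathcal{C}_S$ be the
unital subalgebra of $\End(V)$ which they generate.

Since $s$ commutes with $L$, there is a constant $m_0$ such that
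$p^{m_0}\Ad(z)\fj\subset\fj$ for all $z\in\Xi$. If
$g=z\,t_1^{m_1}\cdots t_l^{m_l}$, with non-negative exponents and $m_i\ge m_0$,
then \eqref{eq:product} applies with $t=t_i$. So for $\lambda\in S$ the
operator $e\,z\lambda(p)\,e$ lies in $(ege)\,\mathcal{C}_S$ for some such $g$
whose exponents are all at most $m_0$. We conclude that
$$(\dim V)^2\le C\max_S\dim\mathcal{C}_S$$
for a constant $C$. A commutative subalgebra of $\End(V)$ with $l\ge1$
generators has dimension at most $(\dim V)^{2-2^{1-l}}$; see \cite{Be} or
\cite[Lemma 4.10]{BZ}. So $\dim V$ is bounded. This proves (2).

\subsection*{The equivariant linear forms}
Choose constants $a\ge c_0$ and $r\ge r(a)$ so large that $V=V(r,a)$ is
non-zero and that all eigenvalues of all elements of $\fj=\fj(r,a)$ have
absolute value at most $\varepsilon$. Here $\varepsilon$ is given by
Lemma~\ref{lem:small}. Take $g_j,\theta_j,\bA_j$ and $\Omega$ from
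Lemma~\ref{lem:polar}.

For each $j$ choose fixed lattices $\Lambda_{0,j}\subset\fl$ and
$\Lambda_{W,j}\subset W$ which are $\theta_j$-stable and are the sums of their
intersections with the weight spaces of $\bA_j$. They exist because $\theta_j$
permutes these weight spaces. Put
$\fj_j=p^k(\Lambda_{0,j}\oplus s\Lambda_{W,j})$. We take the constant $k$ so
large that $\fj_j$ is powerful and
$$\fj_j\subset\Ad(\omega)\fj\qquad\text{for all }\omega\in\Omega\cup\{1\}.$$
Let $V_j$ be the subspace of $\pi$ on which $\exp\fj_j$ acts by $\psi_Z$, and
let $e_j$ be the projection onto it. Then $\pi(\Omega)V\subset V_j$. There are
constants $r',a'$ with $V_j\subset V(r',a')$ for all $j$.

Let $\ell\in\Hom_H(\pi,\chi)$ be non-zero. As $\pi$ is irreducible, $\ell$ is
non-zero on $\pi(g)V$ for some $g\in G$. Put $\fh_g=\Ad(g^{-1})\fh$. By
Lemma~\ref{lem:small}, the form $\ell\circ\pi(g)$ is invariant under
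$\exp(\fj\cap\fh_g)$. So $\psi_Z$ is trivial on this set, and
$$Z\in(\fj\cap\fh_g)^\perp=\fj^\perp+\fh_g^\perp .$$
The space $\fh_g^\perp$ is the $(-1)$-eigenspace of $\theta_g$. Hence
$\theta_g\Gamma=-\Gamma$ for some $\Gamma\in Z+\fj^\perp$.

Multiplying $g$ on the right by an element of $E$ does not change $\pi(g)V$. By
Lemma~\ref{lem:E} we may therefore assume that
$\Gamma\in Z+p^{-r}\Lambda_0^\perp$. Lemma~\ref{lem:rigid} now shows that
$\theta_g(\bL)=\bL$ and $\|\theta_gZ+Z\|\le C_r$. So
$$g=h\,g_j\,t\,\omega,\qquad h\in H,\quad t=\lambda(p),\quad
\lambda\in X_*(\bA_j),\quad\omega\in\Omega .$$
Put $\ell_j=\ell\circ\pi(g_j)$. There is a vector $v\in V_j$ with
$\ell_j(\pi(t)v)\ne0$.

The involutions $\theta_j$ and $\theta_g$ agree on $\fz$, so
$\|\theta_jZ+Z\|\le C_r$. As $Z$ is generic, $|\alpha(\theta_jZ)|=|\alpha(Z)|$
for all weights $\alpha$ occurring in $W$. Thus $\theta_j$ commutes with $s$,
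and $\fj_j$ is $\theta_j$-stable. Write
$\fj_j=\fj_j^+\oplus\fj_j^0\oplus\fj_j^-$ according to the signs of the weights
of $\lambda$. Since $\theta_j$ inverts $\bA_j$, it exchanges $\fj_j^+$ and
$\fj_j^-$. Therefore
$$\fj_j=\mathfrak{d}\oplus(\fj_j^0\oplus\fj_j^-),\qquad
\mathfrak{d}=\{X+\theta_jX:X\in\fj_j^+\}.$$

We compute $e_j$ from this decomposition, using Lemma~\ref{lem:exp}(1). The
form $\ell_j$ is invariant under $\exp\mathfrak{d}$ by Lemma~\ref{lem:small}.
The character $\psi_Z$ is trivial on $\exp\mathfrak{d}$, because $Z$ has weight
zero for $\lambda$. The elements of $\exp(\fj_j^0\oplus\fj_j^-)$ act on
$\pi(t)v$ by $\psi_Z$, because $t^{-1}$ fixes $Z$ and maps
$\fj_j^0\oplus\fj_j^-$ into itself. It follows that
$$\ell_j(e_j\pi(t)v)=\ell_j(\pi(t)v)\ne0 .$$
The vector $e_j\pi(t)v$ lies in $V_j\subset V(r',a')$. This proves (3) and
finishes the proof of Theorem~\ref{thm:main}.\qed

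\section{Large residue characteristic}\label{sec:large}

We now take $\bG$, $\theta$, $\bX$ and $F$ as in Theorem~\ref{thm:B}. In this
section ``bounded'' and ``large'' refer to bounds depending only on
$(\bG,\theta)$ and $D$. There is a bounded $N$ such that $G=\bG(F)$ embeds in
$\GL_N(\Qp)$. We use the following published results. In them $\mathbf{M}$ is a
Levi subgroup of an $F$-parabolic subgroup $\mathbf{P}$ of $\bG$, and $\sigma$
is an irreducible supercuspidal representation of $M$.

\begin{enumerate}
\item[(a)] For any $F$-involution $\theta_1$ of $\bG$, the dimension of
$\Hom_{G^{\theta_1}}(i_P^G\sigma,\C)$ is at most a sum of no more than
$|P\backslash G/G^{\theta_1}|$ terms $\dim\Hom_{M^{\theta'}}(\sigma,\delta)$.
Here $i_P^G$ is parabolic induction, $\theta'$ is an $F$-involution of
$\mathbf{M}$, and $\delta$ is a positive character \cite[\S\S4--5]{Of}.
\item[(b)] For large $p$, the representation $\sigma$ arises from Yu's
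construction \cite[Theorem 8.1]{Fi}. So it is compactly induced from a
representation $\kappa$ of an open subgroup $K$ which fixes a point $y$ of the
reduced building of $M$.
\item[(c)] For large $p$, if $\theta'$ is an $F$-involution of $\mathbf{M}$ and
$\Hom_{K\cap M^{\theta'}}(\kappa,\C)\ne0$, then $\theta'$ fixes $y$
\cite[Proposition 5.20 and Theorem 5.26]{HM}. Hypothesis~C of that paper holds
for large $p$ \cite[\S3.5]{Ka}.
\item[(d)] Let $p$ be odd. Let $Q$ be a finite group whose quotient by its
largest normal $p$-subgroup embeds in $\GL_N(\mathbb{F}_p)$. For any involution
$\theta'$ of $Q$ and any irreducible representation $\rho$ of $Q$, the
dimension of $\rho^{Q^{\theta'}}$ is bounded in terms of $N$ alone \cite{AA2}.
\end{enumerate}

\begin{lemma}\label{lem:orbits}
For large $p$, the number of $P$-orbits on $\bX(F)$ is bounded.
\end{lemma}

\begin{proof}
There are finitely many geometric orbits. Up to conjugacy, they and their
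stabilisers come from $\overline{k}$. So it suffices to bound
$H^1(F,\mathbf{S})$ when $\mathbf{S}$ is an $F$-form of one of finitely many
groups. For large $p$, cocycles with values in the component group factor
through the tame Galois group, which has two generators. So their number is
bounded. By twisting we are reduced to connected $\mathbf{S}$, and then to its
reductive quotient. By \cite[Theorem 1.2]{Ko}, $H^1(F,\mathbf{S})$ is now the
torsion subgroup of the Galois coinvariants of $\pi_1(\mathbf{S})$. Its order
is bounded, because the Galois group acts on $\pi_1(\mathbf{S})$ through a
finite group of bounded order.
\end{proof}

\begin{lemma}\label{lem:cusp}
For large $p$, the numbers $\dim\Hom_{M^{\theta'}}(\sigma,\delta)$ in {\rm(a)}
are bounded.
\end{lemma}

\begin{proof}
Let $\bA$ be the maximal split central torus of $\mathbf{M}$. After twisting
$\sigma$ and $\delta$ by a positive character of $M$, we may assume that
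$\delta$ is trivial on $A^{\theta'}$. Suppose that $h\in M^{\theta'}$ is
compact modulo the centre. Then $h^m=zu$ for some $m\ge1$, with $z\in A$ and
$u$ compact. So $h^{2m}=z\theta'(z)\cdot u\theta'(u)$, and $u\theta'(u)$ is a
product of commuting compact elements. Hence $\delta(h)=1$.

Let $K_1$ be the stabiliser of $y$ in $M$, and put $\tau=\ind_K^{K_1}\kappa$.
This representation is irreducible. The Mackey decomposition and (c) give
$$\Hom_{M^{\theta'}}(\sigma,\delta)\simeq
\prod_g\Hom_{K_1^{\theta'_g}}(\tau,\C).$$
Here $g$ runs over those double cosets in $M^{\theta'}\backslash M/K_1$ for
which $\theta'_g$ fixes $y$.

We first bound each factor. Let $K_0$ be the unique maximal compact subgroup of
$K_1$. The quotient $K_1/K_0$ is a lattice of rank $\dim\bA$. A bounded
multiple of every algebraic character of $\bA$ extends to $\mathbf{M}$, as one
sees by taking determinants on the weight spaces of a faithful representation.
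So $[K_1:AK_0]$ is bounded, and $\tau|_{K_0}$ has bounded length.

The group $K_0$ is conjugate into $\GL_N(\Zp)$. Its quotient by its largest
normal pro-$p$ subgroup acts faithfully on the semisimplification of
$\mathbb{F}_p^N$. Let $Q$ be the quotient of $K_0$ by a $\theta'_g$-stable open
normal pro-$p$ subgroup on which $\tau$ is trivial. Since $p$ is odd,
$K_0^{\theta'_g}$ maps onto $Q^{\theta'_g}$. By (d), each factor has bounded
dimension.

It remains to count the factors. If there is one, let its involution define an
action of $\mathbb{Z}/2$ on $K_1$. As in Lemma~\ref{lem:polar}, the double
cosets in the product inject into the set of $K_1$-classes of involutions in
the non-trivial coset of $K_1\rtimes\mathbb{Z}/2$. This set is
$H^1(\mathbb{Z}/2,K_1)$. The set $H^1(\mathbb{Z}/2,K_1/K_0)$ has at most
$2^{\dim\bA}$ elements. By twisting, it suffices to bound the number of classes
of involutions in any group $K_0\rtimes\mathbb{Z}/2$.

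Such a group is a compact subgroup of $\GL_{2N}(\Qp)$. Each class of
involutions meets a given Sylow $2$-subgroup, which is finite as $p$ is odd. By
Jordan's theorem this subgroup has a normal abelian subgroup $B$ of bounded
index, and $B$ has rank at most $2N$. The involutions in one coset of $B$ form
at most $|H^1(\mathbb{Z}/2,B)|\le2^{2N}$ classes under $B$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The map $g\mapsto g\vartheta g^{-1}$ identifies $\bX$ with a conjugacy class of
involutions in $\bG\rtimes\langle\vartheta\rangle$. So $\bX(F)$ is a finite
union of open orbits $G/G^{\theta_x}$, where each $\theta_x$ is an
$F$-involution of $\bG$. By Frobenius reciprocity,
$$\dim\Hom_G\bigl(\pi,C^\infty(\bX(F))\bigr)
=\sum_x\dim\Hom_{G^{\theta_x}}(\pi,\C).$$
The representation $\pi$ is a quotient of some $i_P^G\sigma$. For large $p$ the
sum is therefore bounded, by (a) and Lemmas~\ref{lem:orbits}
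and~\ref{lem:cusp}. For the remaining primes there are only finitely many
fields $F$ of degree at most $D$, and finitely many embeddings of $k$ in each.
Theorem~\ref{thm:A} applies to every one of them.
\end{proof}

\begin{thebibliography}{DDMS}

\bibitem[Ad]{Ad} J.~D. Adler, \emph{Refined anisotropic $K$-types and
supercuspidal representations}, Pacific J. Math. \textbf{185} (1998).

\bibitem[AA1]{AA1} A.~Aizenbud and N.~Avni, \emph{Bounds on multiplicities of
spherical spaces over finite fields}, J. Pure Appl. Algebra \textbf{223}
(2019).

\bibitem[AA2]{AA2} A.~Aizenbud and N.~Avni, \emph{Bounds on multiplicities of
symmetric pairs of finite groups}, Forum Math. Sigma \textbf{12} (2024).

\bibitem[AAG]{AAG} A.~Aizenbud, N.~Avni and D.~Gourevitch, \emph{Spherical
pairs over close local fields}, Comment. Math. Helv. \textbf{87} (2012).

\bibitem[BO]{BO} Y.~Benoist and H.~Oh, \emph{Polar decomposition for $p$-adic
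symmetric spaces}, Int. Math. Res. Not. (2007).

\bibitem[Be]{Be} I.~N. Bernstein, \emph{All reductive $p$-adic groups are
tame}, Funct. Anal. Appl. \textbf{8} (1974).

\bibitem[BZ]{BZ} I.~N. Bernstein and A.~V. Zelevinsky, \emph{Representations of
the group $GL(n,F)$ where $F$ is a non-archimedean local field}, Russian Math.
Surveys \textbf{31} (1976).

\bibitem[BS]{BS} A.~Borel and J.-P. Serre, \emph{Th\'eor\`emes de finitude en
cohomologie galoisienne}, Comment. Math. Helv. \textbf{39} (1964).

\bibitem[De]{De} P.~Delorme, \emph{Constant term of smooth $H_\psi$-spherical
functions on a reductive $p$-adic group}, Trans. Amer. Math. Soc. \textbf{362}
(2010).

\bibitem[DDMS]{DDMS} J.~D. Dixon, M.~P.~F. du~Sautoy, A.~Mann and D.~Segal,
\emph{Analytic pro-$p$ groups}, second edition, Cambridge University Press,
1999.

\bibitem[Fi]{Fi} J.~Fintzen, \emph{Types for tame $p$-adic groups}, Ann. of
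Math. (2) \textbf{193} (2021).

\bibitem[HM]{HM} J.~Hakim and F.~Murnaghan, \emph{Distinguished tame
supercuspidal representations}, Int. Math. Res. Pap. (2008).

\bibitem[Ho]{Ho} R.~Howe, \emph{Some qualitative results on the representation
theory of $Gl_n$ over a $p$-adic field}, Pacific J. Math. \textbf{73} (1977).

\bibitem[Ka]{Ka} T.~Kaletha, \emph{Regular supercuspidal representations},
J. Amer. Math. Soc. \textbf{32} (2019).

\bibitem[KO]{KO} T.~Kobayashi and T.~Oshima, \emph{Finite multiplicity theorems
for induction and restriction}, Adv. Math. \textbf{248} (2013).

\bibitem[Ko]{Ko} R.~E. Kottwitz, \emph{Stable trace formula: elliptic singular
terms}, Math. Ann. \textbf{275} (1986).

\bibitem[MP]{MP} A.~Moy and G.~Prasad, \emph{Unrefined minimal $K$-types for
$p$-adic groups}, Invent. Math. \textbf{116} (1994).

\bibitem[Na]{Na} S.~Nadimpalli, \emph{Typical representations for level zero
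Bernstein components of $\GL_n(F)$}, arXiv:1908.03392.

\bibitem[Of]{Of} O.~Offen, \emph{On parabolic induction associated with a
$p$-adic symmetric space}, J. Number Theory \textbf{170} (2017).

\bibitem[SV]{SV} Y.~Sakellaridis and A.~Venkatesh, \emph{Periods and harmonic
analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).

\bibitem[Se]{Se} J.-P. Serre, \emph{Groupes de Grothendieck des sch\'emas en
groupes r\'eductifs d\'eploy\'es}, Publ. Math. IH\'ES \textbf{34} (1968).

\bibitem[Ti]{Ti} J.~Tits, \emph{Reductive groups over local fields}, Proc.
Sympos. Pure Math. \textbf{33}, Part 1, Amer. Math. Soc., 1979.

\bibitem[Yu]{Yu} J.-K. Yu, \emph{Construction of tame supercuspidal
representations}, J. Amer. Math. Soc. \textbf{14} (2001).

\end{thebibliography}
\end{document}
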